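\documentclass[reqno]{amsart}
\usepackage{amssymb,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Dt}{\partial_t}
\newcommand{\Dx}{\partial_x}
\newcommand{\nin}{n^{\rm in}}
\newcommand{\eps}{\epsilon}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title[The Onset of Bose-Einstein Condensation]
{The Onset of Bose-Einstein Condensation\\ in the Kompaneets Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Solutions of the Kompaneets equation can begin to lose photons to a
Bose-Einstein condensate at a finite time $t_*$. We classify the
singularities through which this happens. If the initial occupation number
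is bounded, and more generally if $t_*$ precedes an explicit time fixed by
the low-energy slope of the data, then the singularity is always a viscous
shock that strikes the origin. Its profile and blow-up rate are universal,
and the flux into the condensate jumps. At the exceptional time, for smooth
data of finite order, the only alternative is self-similar focusing, after
which the condensate grows like $(t-t_*)^{j/(j-2)}$ for an integer $j\ge3$.
A blackbody hotter than the electrons condenses in this second way, with
$j=4$, and we compute the onset time and the leading coefficient. The main
tools are a Harnack inequality, a maximum principle for the flux, and a
lower bound for the density in terms of its own integral.
\end{abstract}

\maketitle

\section{Introduction}

Radiation in a hot, dilute plasma exchanges energy with matter mainly by
Compton scattering. Suppose that the plasma is homogeneous and
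nonrelativistic, and that its temperature is held fixed. The occupation
number $f(x,t)$ of an isotropic photon field then obeys the
{\sl Kompaneets equation} \cite{K57}
\begin{equation}\label{e:f}
 \Dt f=\frac1{x^2}\,\Dx\bigl[x^4(\Dx f+f+f^2)\bigr],
\end{equation}
where $x>0$ is the photon energy in units of the electron temperature.
For the number density $n=x^2f$ this is the conservation law
\begin{equation}\label{e:n}
 \Dt n=\Dx J,\qquad J=x^2\Dx n+(x^2-2x)n+n^2 .
\end{equation}

\subsection{Bose-Einstein Condensation}

Scattering conserves photons, but no equilibrium of \eqref{e:n} holds more
than $2\zeta(3)$ of them. Zel'dovich and Levich \cite{ZL69} argued that
photons are driven to zero energy, where they form a condensate. Escobedo,
Herrero and Vel\'azquez \cite{EHV98} proved that a flux through $x=0$ can
indeed appear in finite time. Levermore, Liu and Pego \cite{LLP16}
described the global dynamics for a model in which the term $x^2n$ is
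removed from $J$, and Ballew, Iyer, Levermore, Liu and Pego \cite{BILLP23}
did so for \eqref{e:n} itself. By their results each solution has an
{\em onset time} $t_*\in[0,\infty]$. The flux into the condensate is
$n(0,t)^2$; it vanishes before $t_*$ and is positive afterwards.

This theory does not say what happens at the time $t_*$. Two kinds of
examples are known, and both can be understood from the fact that near $x=0$
equation \eqref{e:n} is close to the Burgers equation
$\Dt n=x^2\Dx^2n+2n\Dx n$, with viscosity $x^2$.

The first is a {\em shock}. A front joining $0$ to $a>0$ moves left at
speed $a$, and at position $X$ it has width $X^2/a$. It therefore reaches
the origin as a discontinuity, and $n(0,t)$ jumps. Solutions of this kind
were constructed in \cite{EHV98}.

The second is {\em focusing}. The slope $\sigma=\Dx n(0,t)$, which is the
brightness temperature of the softest photons, obeys the Riccati equation
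\begin{equation}\label{e:ric}
 \sigma'=2\sigma(\sigma-1).
\end{equation}
If $\sigma(0)>1$ it blows up at an explicit time $\bar t$. In
\cite{BILLP23} there are examples with $t_*=\bar t$ in which $n(0,t)$ is
continuous and the profile has a square-root singularity. That paper leaves
open the characterization of the possible singularities.

\subsection{Present Investigation}

We determine how condensation begins, with no assumption that the data are
small, monotone, or close to a particular profile.

If $t_*<\bar t$, the onset is {\em always} a shock. This covers every
condensing solution with bounded initial occupation number, since then
$\bar t=\infty$. The flux jumps, and the blow-up rates
\[
 \sup_x\frac nx\sim\frac1{t_*-t},\qquad
 \sup_{x\le1}\Dx n\sim\frac1{4(t_*-t)^2}
\]
hold with constants that do not depend on the solution.

If $t_*=\bar t$ and the data are smooth and of finite order, then either
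the same shock occurs or the solution converges to one of a discrete family
of self-similar waves. The member of the family is read off from the Taylor
series of the data. In particular, a blackbody at temperature $\theta>1$
begins to condense exactly at $t_*=\frac12\log\frac{\theta}{\theta-1}$. It
forms a cube-root singularity, and just afterwards the condensate contains
about $60(\theta-1)^5(t-t_*)^2$ photons.

Three ideas enter. First, the flux minus a uniformly convex function of $n$
is a supersolution up to a bounded error. Hence a steep front stays steep,
and this forces the solution to have a unique limiting structure at each
point $(0,T)$. Second, a lower bound for $n$ in terms of its integral
excludes arbitrarily weak fronts when $t_*<\bar t$. Third, in coordinates
that follow the focusing wave, \eqref{e:n} becomes a Hamilton-Jacobi
equation for which sharp barriers can be written down.

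\subsection{Literature on Related Problems}

The closest works are \cite{EHV98} and \cite{BILLP23}, which provide the
examples above and the well-posedness theory that we use. Formal and
numerical studies of condensation for \eqref{e:f} include
\cite{CL86,JPR06}, and a hyperbolic model is analyzed in \cite{BIP16}. The
self-similar waves that we find are the familiar ones of the inviscid
Burgers equation; see \cite{EF09}.

Several of our tools adapt known ideas. The lower bound for $n$ is in the
spirit of the auxiliary functions of Friedman and McLeod \cite{FM85}. The
Harnack inequality has the form found by Li and Yau \cite{LY86}, and we
derive it from the Oleinik inequality and the linear subsolutions of
\cite{LLP16,BILLP23}. We use the representation of entire solutions of the
Burgers equation in Gallay and Scheel \cite{GS24}, which corresponds to
Widder's theorem on positive caloric functions \cite{W63}. Subtracting the
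Rankine-Hugoniot chord from the flux is also a key step in \cite{GS24}.
For singularities of other bosonic Fokker-Planck equations see Hopf
\cite{H24}, and for boundary singularities of viscous Hamilton-Jacobi
equations see Porretta and Souplet \cite{PS20}.

\subsection{Plan of the Paper}

Section~\ref{s:main} states the results, and Section~\ref{s:est} collects
estimates near $x=0$. Section~\ref{s:struct} describes the solution near an
arbitrary point $(0,T)$. The cases $t_*<\bar t$ and $t_*=\bar t$ are treated
in Sections~\ref{s:shock} and~\ref{s:focus}. In Section~\ref{s:gen} we show
that, for almost all data, the shock arrives alone.

\section{Main results}\label{s:main}

\subsection{Initial-Value Problem}

We consider \eqref{e:n} for $x,t>0$, with $J\to0$ as $x\to\infty$ and no
boundary condition at $x=0$. The initial density $\nin$ is always assumed
continuous on $[0,\infty)$, nonnegative and not identically zero, with
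$x^2\nin\to0$ as $x\to\infty$. We use the following results of \cite{EHV98}
and \cite[Section~2]{BILLP23}.

\begin{itemize}
\item[(K1)] There is a unique nonnegative solution
$n\in C([0,\infty);L^1)$ that is classical for $x,t>0$ and bounded on
bounded time intervals.
\item[(K2)] The solution map is an $L^1$ contraction. Bounded nonnegative
sub- and supersolutions that satisfy the condition at infinity remain
ordered if they are ordered initially.
\item[(K3)] The limit $n(0,t)=n(0^+,t)$ exists for $t>0$, and
$\int_0^\infty(\nin-n(\cdot,t))\,dx=\int_0^tn(0,s)^2\,ds$. There is
$t_*\in[0,\infty]$ such that $n(0,t)=0$ for $0<t<t_*$ and $n(0,t)>0$ for
$t>t_*$. If $\int_0^\infty\nin\,dx>2\zeta(3)$, then $t_*<\infty$.
\end{itemize}

By interior parabolic theory, $n$ is smooth and positive for $x,t>0$, and
continuous for $x>0$, $t\ge0$. The number of photons with energy at most
$x$, the condensate included, is
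\[
 m(x,t)=\int_0^\infty\nin\,dy-\int_x^\infty n(y,t)\,dy .
\]
Thus $m(0,t)$ is the size of the condensate, $m_x=n$, and
\begin{equation}\label{e:m}
 m_t=J=x^2m_{xx}+\beta m_x+m_x^2,\qquad \beta=x^2-2x .
\end{equation}

\subsection{Structure of Singularities}

The first theorem holds at every positive time. Given a compact set
$A\subset\R$, we call the bounded components of $\R\setminus A$ its
{\em gaps}. We put $G(p)=(p_1+p_2)p-p_1p_2$ if $p$ lies in a gap
$(p_1,p_2)$, and $G(p)=p^2$ otherwise.

\begin{thm}[Structure at the origin]\label{t:struct}
Let $T>0$. Then $a_-=\lim_{t\uparrow T}n(0,t)$ exists, and there is a
compact set $A=A(T)$ with minimum $a_-$ and maximum $a_+=n(0,T)$ such that:
\begin{itemize}
\item[(i)] (Flux law.) $J-G(n)\to0$ as $(x,t)\to(0,T)$ with $t\le T$.
\item[(ii)] (Outer profile.) Locally uniformly for $\xi\ge0$,
\[
 \lim_{\tau\downarrow0}\frac{m(\xi\tau,T-\tau)-m(0,T)}{\tau}
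 =\max_{p\in A}\,(p\xi-p^2).
\]
\item[(iii)] (Inner profile.) For each gap $(p_1,p_2)$ there is a curve
$X(t)=(p_1+p_2+o(1))(T-t)$ such that, in $C^1_{\rm loc}(\R)$ as
$t\uparrow T$,
\[
 n\bigl(X(t)+X(t)^2\xi,t\bigr)\to p_1+\frac{p_2-p_1}{1+e^{-(p_2-p_1)\xi}} .
\]
\item[(iv)] (Growth.) $m(0,t)-m(0,T)=(a_+^2+o(1))(t-T)$ as $t\downarrow T$.
\end{itemize}
\end{thm}

Part (i) shows in particular that $J(x,T)\to n(0,T)^2$ for every $T>0$.
This was known only after integration in time, and is raised as a question
in \cite{BILLP23}.

\subsection{Onset of Condensation}

From now on we assume that
\begin{equation}\label{e:s0}
 \sigma_0:=\limsup_{x\to0}\frac{\nin(x)}x<\infty .
\end{equation}
Let $\sigma(t)$ solve \eqref{e:ric} with $\sigma(0)=\sigma_0$. Its blow-up
time, the {\em Riccati time}, is
\[
 \bar t=\infty\quad\text{if }\sigma_0\le1,\qquad
 \bar t=\frac12\log\frac{\sigma_0}{\sigma_0-1}\quad\text{if }\sigma_0>1 .
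\]

\begin{thm}[Universal shock]\label{t:shock}
Suppose $T:=t_*<\bar t$. Then $T>0$, $n(0,T)>0$, and $0$ is an isolated
point of $A(T)$. Let $a$ be the least positive element of $A(T)$, and write
$\tau=T-t$. Then:
\begin{itemize}
\item[(i)] (Jump.) As $t\downarrow T$ we have
$m(0,t)\sim n(0,T)^2(t-T)$.
\item[(ii)] (Profile.) There is a curve $X(t)\sim a\tau$ such that for
every $c\in(0,2a)$,
\[
 \lim_{t\uparrow T}\ \sup_{0<x\le c\tau}
 \left|n(x,t)-\frac a{1+e^{-a(x-X(t))/X(t)^2}}\right|=0 .
\]
\item[(iii)] (Rates.) As $t\uparrow T$ we have
$\tau\sup_{x>0}(n/x)\to1$ and $\tau^2\sup_{0<x\le1}\Dx n\to\frac14$.
\item[(iv)] (Occupation number.) If $\nin/x^2$ is bounded, then
$\tau^2\sup_{x>0}f\to1/a$ as $t\uparrow T$.
\end{itemize}
\end{thm}

If $a<n(0,T)$, further waves behind the shock reach the origin at the same
instant. This coincidence is exceptional.

\begin{thm}[Generic shocks arrive alone]\label{t:gen}
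Suppose $t_*<\bar t$ for the data $\nin$. For $k\ge1$ let $\psi_k\ge0$ be
continuous, nonzero and supported in $(0,1/k)$, with $\sum\psi_k\le x^2$.
Then for almost every $\omega\in[0,1]^{\mathbb N}$, the solution with data
$\nin+\sum\omega_k\psi_k$ satisfies $A(t_*)=\{0,a\}$ at its own onset time.
In particular $a=n(0,t_*)$.
\end{thm}

To treat the remaining case, suppose that $\nin$ is smooth near $0$, with
$\nin(0)=0$ and $\sigma_0>1$. Put $b(t)=1/\sigma(t)=1-e^{-2(\bar t-t)}$.
Define $d_i(0)$ by the Taylor expansion
\[
 \int_0^x\nin\,dy+\frac{x^3}6\ \sim\
 \frac{\sigma_0x^2}2+\sum_{i\ge3}d_i(0)(\sigma_0x)^i ,
\]
and define $d_i(t)$ for $t<\bar t$ by the triangular system
\begin{equation}\label{e:di}
 d_i'=i(i-1)d_i+\frac1{b^2}\sum_{\substack{k+l=i+2\\ k,l\ge3}}kl\,d_kd_l
 -\frac{b^4}4\,\delta_{i4}.
\end{equation}
If $d_3,\dots,d_{i-1}$ tend to $0$ as $t\uparrow\bar t$, then by induction
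they are $O(b^5)$, the forcing of $d_i$ is $O(b^4)$, and $d_i$ has a finite
limit. The {\em order} of $\nin$ is the first $j\ge3$ for which this limit
is nonzero, and we set $\gamma=-d_j(\bar t)$. For each $\sigma_0$, only one
Taylor series fails to have finite order. Typically $j=3$ and
\[
 \gamma=-\frac{1+\Dx^2\nin(0)}{6(\sigma_0-1)^3}.
\]

\begin{thm}[Onset at the Riccati time]\label{t:focus}
Let $\nin$ be as above, of finite order $j$. Then $t_*\le\bar t$, and the
inequality is strict if $\gamma<0$. If $T:=t_*=\bar t$, one of the
following holds.
\begin{itemize}
\item[(a)] (Shock.) $n(0,T)>0$, the point $0$ is isolated in $A(T)$, and
conclusions (i)--(iii) of Theorem~\ref{t:shock} hold.
\item[(b)] (Focusing.) $n(0,T)=0$, and locally uniformly for $\xi\ge0$,
$s\in\R$,
\begin{equation}\label{e:ss}
 \lim_{\eps\downarrow0}\eps^{-j}m(\eps^{j-1}\xi,T+\eps^{j-2}s)
 =\max_{v\ge0}\,(v\xi+sv^2-\gamma v^j).
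\end{equation}
In particular, as $x\downarrow0$ and $t\downarrow T$ respectively,
\[
 n(x,T)\sim\Bigl(\frac x{j\gamma}\Bigr)^{\frac1{j-1}},\qquad
 m(0,t)\sim\frac{j-2}j\Bigl(\frac2{j\gamma}\Bigr)^{\frac2{j-2}}
 (t-T)^{\frac j{j-2}} .
\]
\end{itemize}
\end{thm}

Let $B_\theta(x)=x^2/(e^{x/\theta}-1)$ denote the blackbody density at
temperature $\theta$.

\begin{cor}[Hot blackbodies]\label{c:bb}
Let $\theta>1$. Suppose that $\nin\le B_\theta$ is smooth near $0$, with
$\sigma_0=\theta$. Then $t_*=\bar t$ and alternative (b) holds, with $j=3$
if $\Dx^2\nin(0)<-1$ and $j=4$ otherwise. For $\nin=B_\theta$,
\[
 n(x,t_*)\sim\bigl(60(\theta-1)^5x\bigr)^{1/3},\qquad
 m(0,t)\sim60(\theta-1)^5(t-t_*)^2 .
\]
\end{cor}

\begin{rem}
Two questions are not settled here. When $t_*=\bar t$ and the data have no
finite order, we obtain only Theorem~\ref{t:struct}. Also, for the
exceptional data in Theorem~\ref{t:gen}, we do not prove that $A(t_*)$ is
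finite.
\end{rem}

\section{Estimates near the origin}\label{s:est}

We will use the linear operators
\[
 \cL=\Dt-x^2\Dx^2-(\beta+2n)\Dx,\qquad \cM=\cL-2x\Dx+2-2x .
\]
From \eqref{e:m} and its derivatives we obtain
\begin{equation}\label{e:ids}
 \cL m=-n^2,\qquad \cL J=0,\qquad \cL n=2xn_x+\beta'n,\qquad \cM n=0 .
\end{equation}

\subsection{Maximum principle.}
No condition at $x=0$ is needed in the following lemma.

\begin{lem}\label{l:mp}
Let $\Omega=\{t_0<t\le t_1,\ l(t)<x<r(t)\}$, where $0\le l<r$ are
continuous. Let $u$ be continuous on $\overline\Omega\cap\{x>0\}$, with
$u\le Cx^{-2}$. Suppose that at the points of $\Omega$ where $u>0$, the
function $u$ is smooth and
\[
 u_t\le x^2u_{xx}+Bu_x+cu,\qquad\text{where } B\ge-Cx,\quad c\le C .
\]
If $u\le0$ on $(\overline\Omega\setminus\Omega)\cap\{x>0\}$, then $u\le0$
in $\Omega$.
\end{lem}

\begin{proof}
The function $\eps e^{(13+4C)t}x^{-3}$ is a strict supersolution, and it
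exceeds $u$ near $x=0$. So $u$ cannot touch it from below at a first time.
Let $\eps\to0$.
\end{proof}

The lemma compares $m$ with any sub- or supersolution $\tilde m$ of
\eqref{e:m} that has $\tilde m_x\ge-Cx$, by taking $B=\beta+n+\tilde m_x$.
It compares $n$ with any sub- or supersolution $\tilde n$ of \eqref{e:n}
that is Lipschitz in $x$, by taking $B=x^2+2n$ and $c=2\tilde n_x+2x-2$.

\subsection{Slope bounds.}
For $x_0\le1$, the function $N(\xi,s)=n(x_0+x_0^2\xi,t+x_0^2s)$ satisfies
\begin{equation}\label{e:N}
 N_s=(1+x_0\xi)^2N_{\xi\xi}+(2N+x^2)N_\xi+x_0^2(2x-2)N,\qquad
 x=x_0+x_0^2\xi .
\end{equation}
Interior parabolic estimates bound all derivatives of $N$ at $(0,0)$. Thus
on $(0,1]\times[t_0,t_1]$, for $t_0>0$, we have the first two of the bounds
\begin{equation}\label{e:ol}
 x^2|n_x|\le C,\qquad |J|\le C,\qquad n_x\ge-C .
\end{equation}
Here $C$ depends only on $t_0$, $t_1$ and the supremum of $n$ for
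$t\le t_1$. The third bound is the Oleinik inequality of
\cite{LLP16,BILLP23}. To see that it has this dependence, note that
$q=-n_x$ satisfies
\[
 q_t\le x^2q_{xx}+(2x+x^2+2n)q_x-q^2\qquad\text{where }q\ge2,
\]
and apply Lemma~\ref{l:mp} to $(t-t_0/2)(q-C)-1$.

By \eqref{e:ol}, $n(x,t)\le n(r,t)+Cr$ for $x\le r$. Letting $t\to T$ and
then $r\to0$, we get
\begin{equation}\label{e:usc}
 \limsup_{(x,t)\to(0,T)}n(x,t)\le n(0,T)\qquad\text{for every }T>0 .
\end{equation}

\subsection{A Harnack inequality.}

\begin{lem}\label{l:har}
Let $T>0$. There are $C,\delta>0$, depending only on $T$ and the supremum
of $n$ for $t\le2T$, such that if $T-\delta\le t_1<t_2\le T+\delta$,
$h=t_2-t_1$ and $x_1,x_2\in[0,\delta]$, then
\begin{gather}
 m(x_2,t_2)\ge m(x_1,t_1)-\frac{(x_1-x_2)^2}{4h}-C(x_1^2+x_2^2),
 \label{e:har}\\
 n(0,t_2)\ge e^{-Ch}n(0,t_1).\label{e:pers}
\end{gather}
If $m(0,t_2)=0$, then also $n(x_1,t_1)\le x_1/h+Cx_1$.
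\end{lem}

\begin{proof}
Let $\Lambda$ exceed the constant in \eqref{e:ol}, and put
\[
 Q(x,t)=\alpha(t)+p(t)x-\tfrac12\Lambda x^2,\qquad
 \alpha'=p^2,\qquad p'=-(2\Lambda+3)p .
\]
Choose the values at $t_1$ so that $Q(\cdot,t_1)$ is tangent to
$m(\cdot,t_1)$ at $x_1$. That is, $p_1=n(x_1,t_1)+\Lambda x_1$ and
$\alpha_1=m(x_1,t_1)-p_1x_1+\frac12\Lambda x_1^2$. Then $Q\le m$ at time
$t_1$ on $[0,1]$. If $\Lambda$ is large and then $\delta$ is small, we have
$Q(1,t)\le0$. For $x\le1$,
\[
 Q_t-x^2Q_{xx}-\beta Q_x-Q_x^2=-px-x^2(\Lambda+\Lambda^2+p-\Lambda x)\le0 .
\]
Hence $Q\le m$. With $\kappa=e^{-(4\Lambda+6)h}$ this gives
\[
 m(x_2,t_2)\ge m(x_1,t_1)-p_1(x_1-\kappa x_2)+\kappa hp_1^2
 -\tfrac12\Lambda x_2^2 .
\]
Minimizing over $p_1$ yields \eqref{e:har}. If $x_2=0$ and $m(0,t_2)=0$,
the same inequality gives $p_1\le x_1/(\kappa h)$, which implies the last
claim.

Finally, let $x_1=0$. The function $p-\Lambda x$ lies below $n$ at $t=t_1$
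and at $x=1$. Where it is positive it is a subsolution of \eqref{e:n}. So
it stays below $n$, and \eqref{e:pers} follows.
\end{proof}

Now assume \eqref{e:s0}. If $k'=2k^2+k$, then $k(t)x$ is a supersolution of
\eqref{e:n} for $x\le1$. Taking $k(0)$ large, we find $n\le Cx$ for a short
time, so $t_*>0$. Lemma~\ref{l:har} then shows that
\begin{equation}\label{e:lin}
 n/x\ \text{ is bounded on }(0,\infty)\times[0,t_1]\ \text{ for each }t_1<t_* .
\end{equation}
If $T=t_*<\infty$, it also shows that for small $\tau=T-t>0$,
\begin{equation}\label{e:typeI}
 m\le\frac{x^2}{4\tau}+Cx^2\quad(0<x\le1),\qquad
 n\le\frac x\tau+Cx\quad(x>0).
\end{equation}

\subsection{Propagation of Taylor expansions.}

\begin{lem}\label{l:tay}
Let $t_1<t_*$ and $k\ge2$. Let $\tilde m=O(x^2)$ be a polynomial in $x$
whose coefficients are smooth on $[0,t_1]$. Suppose that it solves
\eqref{e:m} up to an error $O(x^{k+1})$. If $m\le\tilde m+o(x^k)$ as
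$x\to0$ at time $0$, then the same holds at each time $t\le t_1$. This
remains true with $\le$ replaced by $\ge$.
\end{lem}

\begin{proof}
The difference $u=m-\tilde m$ satisfies $u_t=x^2u_{xx}+Bu_x+O(x^{k+1})$,
and $|B|\le Cx$ by \eqref{e:lin}. Compare $\pm u$ on $(0,1]$ with
$e^{C't}(\eps x^k+C_\eps x^{k+1})$, where $C'$ is independent of $\eps$.
\end{proof}

We may take $k=2$ and $\tilde m=\sigma x^2/2$. This gives
\begin{equation}\label{e:slope}
 \limsup_{x\to0}m(x,t)/x^2\le\sigma(t)/2\qquad
 \text{for }t<\min(t_*,\bar t).
\end{equation}
If $\nin/x\to\sigma_0$, then $m/x^2\to\sigma(t)/2$. In that case
\eqref{e:lin} implies $t_*\le\bar t$, a bound obtained in \cite{BILLP23}.

\section{Structure of singularities}\label{s:struct}

In this section we prove Theorem~\ref{t:struct}. Fix $T>0$. By
\eqref{e:pers}, the function $e^{Ct}n(0,t)$ is nondecreasing near $T$, so
$a_-$ exists. Together with \eqref{e:usc}, this shows that $n(0,t)\to a_+$
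as $t\downarrow T$, which proves part (iv).

\subsection{Limits at the viscous scale.}
Let $(x_k,t_k)\to(0,T)$ with $t_k\le T$. By \eqref{e:N}, a subsequence of
$n(x_k+x_k^2\xi,t_k+x_k^2s)$ converges in $C^\infty_{\rm loc}(\R^2)$ to a
bounded solution of
\begin{equation}\label{e:burg}
 N_s=N_{\xi\xi}+2NN_\xi,\qquad(\xi,s)\in\R^2 ,
\end{equation}
and the rescaled flux converges to $N_\xi+N^2$. We call $N$ a {\em viscous
limit}.

By \cite[Section~5]{GS24}, applied to $-2N$, each bounded solution of
\eqref{e:burg} has the following form. There is a probability measure
$\mu$, supported in the closure of the range of $N$, such that
\begin{equation}\label{e:rep}
 N=\int p\,d\mu_{\xi,s},\qquad N_\xi+N^2=\int p^2\,d\mu_{\xi,s},\qquad
 d\mu_{\xi,s}=\frac{e^{p\xi+p^2s}\,d\mu(p)}{\int e^{p\xi+p^2s}\,d\mu}.
\end{equation}
Thus $N_\xi$ is the variance of $\mu_{\xi,s}$. If it vanishes at one point,
then $N$ is constant.

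Let $A$ be the set of all $p$ such that $(n,J)\to(p,p^2)$ along some
sequence $(x_k,t_k)\to(0,T)$ with $t_k<T$. This set is compact. If $N$ is a
viscous limit and $p\in\supp\mu$, then $\mu_{-2ps,s}\to\delta_p$ as
$s\to-\infty$. A diagonal argument therefore gives
\begin{equation}\label{e:supp}
 \supp\mu\subset A .
\end{equation}
If $(T-t_k)/x_k^2$ has a bounded subsequence, then $N(\cdot,s)\equiv a_+$
for some $s$, and so $N\equiv a_+$. Hence $a_+\in A$ and $J(x,T)\to a_+^2$
as $x\to0$. The last fact also holds at each time $t<T$, so $a_-\in A$. By
\eqref{e:ol} and \eqref{e:usc}, all limit points of $n$ as
$(x,t)\to(0,T)$, $t\le T$, lie in $[a_-,a_+]$. Thus $A$ has the stated
minimum and maximum.

\subsection{Steep fronts stay steep.}

\begin{lem}\label{l:steep}
Let $N$ be a nonconstant viscous limit, with $p_1=\min\supp\mu$ and
$p_2=\max\supp\mu$. Then $(p_1,p_2)$ is a gap of $A$, and $\mu$ is
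supported on $\{p_1,p_2\}$.
\end{lem}

\begin{proof}
By \eqref{e:supp} it suffices to show that $A\cap(p_1,p_2)=\emptyset$. Put
\[
 W(p)=(p-p_1)(p_2-p),\qquad \psi(p)=p^2+\tfrac12W(p),\qquad
 \Theta=J-\psi(n).
\]
Since $\psi''=1$, the identities \eqref{e:ids} give, for $x\le1$ and $t$
near $T$,
\begin{equation}\label{e:Theta}
 \cL\Theta=(xn_x)^2-2\psi'(n)\,xn_x-\psi'(n)\beta'n\ge-C .
\end{equation}
Let $\delta\in(0,1)$. The constants $C$ below do not depend on $\delta$.

\smallskip\noindent 1. (The limit becomes steep.) By \eqref{e:rep} we have
$W(N)-N_\xi=\int W\,d\mu_{\xi,s}$. We claim that this tends to $0$ as
$s\to+\infty$, uniformly in $\xi$. The weight in \eqref{e:rep} is
proportional to $e^{s(p-p_0)^2}$, where $p_0=-\xi/2s$. Let $\eta>0$ be
small. On $[p_1+\eta,p_2-\eta]$ this weight is smaller, by a factor
$e^{-s\eta^2/4}$, than it is within distance $\eta/2$ of the endpoint
farther from $p_0$. Both endpoints belong to $\supp\mu$, and the claim
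follows.

Fix $s_0$ so that $N_\xi\ge W(N)-\delta$ at time $s_0$. Then fix $\Xi$ so
that $N(-\Xi,s_0)\le p_1+\delta$ and $N(\Xi,s_0)\ge p_2-\delta$. Since $N$
is nonconstant, $(T-t_k)/x_k^2\to\infty$. So $t_k':=t_k+x_k^2s_0<T$ for
large $k$.

\smallskip\noindent 2. (A bound at one time.) Note that
$\Theta=x^2n_x+\beta n-\frac12W(n)$. By step 1, for large $k$ we have
$\Theta(x,t_k')\ge-2\delta$ when $|x-x_k|\le\Xi x_k^2$. On the rest of
$(0,\delta]$, the Oleinik inequality gives $n\le p_1+C\delta$ to the left
of this interval and $n\ge p_2-C\delta$ to the right. There
$W(n)\le C\delta$ and $x^2n_x+\beta n\ge-C\delta$. Hence
$\Theta(\cdot,t_k')\ge-C\delta$ on all of $(0,\delta]$.

\smallskip\noindent 3. (A bound at later times.) The function $\Theta$ is
continuous at $(\delta,T)$. So for large $k$ we also have
$\Theta(\delta,t)\ge-C\delta$ for $t\in[t_k',T]$. By \eqref{e:Theta} and
Lemma~\ref{l:mp},
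\[
 \Theta\ge-C\delta-C(T-t_k')\qquad\text{on }(0,\delta]\times[t_k',T].
\]
If $p\in A$, then $\Theta\to-\frac12W(p)$ along a sequence that eventually
lies in this set. Letting $k\to\infty$ and then $\delta\to0$, we obtain
$W(p)\le0$.
\end{proof}

\subsection{Proof of Theorem~\ref{t:struct}.}
By Lemma~\ref{l:steep}, a viscous limit is either a constant in $A$ or a
traveling wave across a gap $(p_1,p_2)$, with
\begin{equation}\label{e:tw}
 N_\xi=(N-p_1)(p_2-N),\qquad N_s=(p_1+p_2)N_\xi .
\end{equation}
In both cases $N_\xi+N^2=G(N)$. This proves (i).

For (iii), let $p=(p_1+p_2)/2$. By \eqref{e:tw}, at the points near $(0,T)$
where $n=p$ and $t<T$, we have $n_x>0$ and $n_t/n_x=p_1+p_2+o(1)$. Choose
$(0,r]\times[t_0,T)$ in this neighborhood so that $n(\cdot,T)>p$ on $(0,r]$
and $n(r,\cdot)>p$ on $[t_0,T]$. At each time $t\in[t_0,T)$ the equation
$n=p$ has at most one root $X(t)$ in $(0,r)$. Since $p_1\in A$, it has a
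root at a sequence of times tending to $T$. The implicit function theorem
continues each such root backward to $t_0$, with $X'=-n_t/n_x<0$. So $X$ is
defined on $[t_0,T)$. It tends to $0$ because $n(\cdot,T)>p$, and
$X'\to-(p_1+p_2)$. The profile follows from \eqref{e:tw} and $N(0,0)=p$.

For (ii), observe that the quotients are uniformly Lipschitz in $\xi$, have
second derivative at least $-C\tau$, and tend to $-a_-^2$ at $\xi=0$. Any
limit $\bar m$ is thus convex, with slopes in $[a_-,a_+]$. This proves (ii)
if $a_-=a_+$. Otherwise let $a_-<p<p'<a_+$, choose $r$ with
$n(\cdot,T)>p'$ on $(0,r]$, and set
\[
 Y_p(t)=\max_{0\le x\le r}\bigl(px-m(x,t)+m(0,T)\bigr).
\]
Then $Y_p$ is Lipschitz and $Y_p(T)=0$. As $t\uparrow T$ the maximizers
tend to $0$. They are positive because $n(0,t)<p$, so $n=p$ there. By (i),
$Y_p'=-J=-G(p)+o(1)$ almost everywhere, and hence $Y_p=(G(p)+o(1))\tau$.
The same holds for $p'$. A maximizer $x$ for $Y_p$ therefore satisfies
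$(p'-p)x\le Y_{p'}-Y_p=O(\tau)$. It follows that
$\sup_{\xi\ge0}(p\xi-\bar m(\xi))=G(p)$. By convex duality,
\[
 \bar m(\xi)=\sup_{a_-<p<a_+}(p\xi-G(p))=\max_{p\in A}\,(p\xi-p^2),
\]
where the last step uses that $G$ is affine on gaps. \hfill$\Box$

\section{Condensation by a shock}\label{s:shock}

This section proves Theorem~\ref{t:shock}. Throughout, $T=t_*\in(0,\infty)$
and $\tau=T-t$. Thus $\min A=0$ and $m(0,T)=0$.

\subsection{Consequences of a gap.}

\begin{prop}\label{p:gap}
If $(0,a)$ is a gap of $A$, then conclusions (i)--(iii) of
Theorem~\ref{t:shock} hold.
\end{prop}

\begin{proof}
Part (i) is Theorem~\ref{t:struct}(iv). Let $X$ be the curve associated
with the gap $(0,a)$. The limit in Theorem~\ref{t:struct}(ii) equals
$(a\xi-a^2)_+$ for $\xi\le2a$. By the Oleinik inequality, $n\le a+o(1)$ for
$x\le c\tau$ when $c<2a$. On this interval $n$ is nonnegative and
nondecreasing up to $O(\tau)$. So the local convergence in
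Theorem~\ref{t:struct}(iii) is uniform there, which proves (ii).

The lower bounds in (iii) follow from Theorem~\ref{t:struct}(iii), and the
upper bound for $n/x$ is in \eqref{e:typeI}. To bound $n_x$, take any
$x_k\in(0,1]$ and $\tau_k\downarrow0$, and put
\[
 N_k(\xi,s)=\frac{\tau_k}{x_k}\,
 n\bigl(x_k(1+\tau_k\xi),\,T-\tau_k+\tau_k^2s\bigr).
\]
On compact sets we have $0\le N_k\le1+o(1)$ by \eqref{e:typeI}, and $N_k$
solves \eqref{e:burg} up to coefficients of size $O(\tau_k)$. A subsequence
converges in $C^1_{\rm loc}$ to a solution $N$ of \eqref{e:burg} with
values in $[0,1]$. By \eqref{e:rep}, $N_\xi$ is the variance of a measure
on $[0,1]$, so it is at most $\frac14$. Since
$\partial_\xi N_k(0,0)=\tau_k^2n_x(x_k,T-\tau_k)$, this finishes the proof.
\end{proof}

\subsection{Exclusion of weak fronts.}
We now build a subsolution from the solution itself. Let
\[
 z=m/x^2,\qquad \phi(\zeta)=(1-e^{-\zeta/2})_+ .
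\]
The quantity $z$ is bounded where $n=O(x)$, and becomes large behind a
front.

\begin{lem}\label{l:bar}
Let $K_0\ge1$ and $t_0>0$. For $t_0\le t\le t_1:=t_0+1/(24K_0)$ put
\[
 K(t)=\frac{K_0}{1-12K_0(t-t_0)},\qquad
 \Phi=\Bigl(\frac{K_0}K\Bigr)^3\phi(z-K).
\]
Then $\cL\Phi\le0$ and $\cM\Phi\le0$ wherever $x\le1$ and $\Phi>0$.
\end{lem}

\begin{proof}
Let $q=xz_x=n/x-2z$. From $\cL(x^2z)=-n^2$ we compute
\[
 \cL z=4q-q^2+4z^2-2(1-x)z .
\]
Put $\zeta=z-K>0$. Since $K'=12K^2$ and $\phi''=-\phi'/2$,
\[
 (K/K_0)^3\cL\Phi\le-36K\phi+\phi'\bigl(4q-\tfrac12q^2+4z^2-12K^2\bigr).
\]
For $\cM\Phi$, we replace $4q$ by $2q$ and add $2\phi$. In both cases the
terms in $q$ sum to at most $8\le8K^2$. Moreover
$\phi'\le\phi/(\zeta+\zeta^2/4)$, so
\[
 \phi'\,(4z^2-4K^2)=\phi'\,(8K\zeta+4\zeta^2)\le(8K+16)\phi .
\]
Both expressions are therefore at most $(18-28K)\phi<0$.
\end{proof}

\subsection{Proof of Theorem~\ref{t:shock}.}
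We saw in Section~\ref{s:est} that $T>0$. Since $T<\bar t$, the number
$K_0=1+\max_{[0,T]}\sigma$ is finite. Choose $t_0\in(0,T)$ so close to $T$
that $t_1>T$ in Lemma~\ref{l:bar}. By \eqref{e:slope} there is
$\rho\in(0,1)$ with
\begin{equation}\label{e:rho}
 \Phi(x,t_0)=0\qquad\text{for }x\le\rho .
\end{equation}
Let $c_0>0$ be a lower bound for $n$ on $[\rho,1]\times[t_0,t_1]$. Then
$c_0\Phi\le n$ at $t=t_0$ and at $x=1$. Since $\cM n=0$,
Lemma~\ref{l:mp} gives $n\ge c_0\Phi$. With $c_1=c_0/8$ we obtain the key
inequality
\begin{equation}\label{e:key}
 n\ge c_1\,\phi\bigl(m/x^2-2K_0\bigr)\qquad\text{on }(0,1]\times[t_0,t_1].
\end{equation}

For $t>T$ we have $m(0,t)>0$, so \eqref{e:key} gives $n(0,t)\ge c_1$. By
\eqref{e:usc}, $n(0,T)\ge c_1$.

Next let $p\in A$ be positive, and let $(x_k,t_k)$ be a sequence along
which $(n,J)\to(p,p^2)$. Its viscous limit has $N_\xi(0,0)=0$, so
$N\equiv p$. For fixed $\xi>0$, at the point $(x_k+x_k^2\xi,t_k)$ we then
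have $n\to p$ and $z\ge p\xi-o(1)$. By \eqref{e:key},
$p\ge c_1\phi(p\xi-2K_0)$. Letting $\xi\to\infty$ gives $p\ge c_1$. Thus
$0$ is isolated in $A$, and Proposition~\ref{p:gap} yields (i)--(iii).

It remains to prove (iv). By (ii), $n\to0$ uniformly for $x\le a\tau/2$. So
\eqref{e:key} shows that $z$ is bounded there for $t\ge t_2$, with some
$t_2<T$. The Oleinik inequality gives $xn(x,t)\le m(2x,t)+Cx^2$, so
$n\le Cx$ for $x\le a\tau/4$. Wherever $n\le Cx$ and $x\le1$, we have
$\cM(e^{C't}x^2)\ge0$ for large $C'$. By \eqref{e:lin} and
Lemma~\ref{l:mp}, $n\le Cx^2$ for $t\le t_2$. Comparison with a multiple of
$e^{C't}x^2/\tau$ in the region $x<a\tau/4$, $t\ge t_2$, then gives
$f\le C/\tau$ there.

On $[a\tau/4,3a\tau/2]$, part (ii) shows that $\tau^2\sup f\to1/a$. For
$x\ge3a\tau/2$, \eqref{e:typeI} gives $\tau^2f\le2/(3a)+o(1)$. This proves
(iv). \hfill$\Box$

\section{Condensation at the Riccati time}\label{s:focus}

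Here we prove Theorem~\ref{t:focus} and Corollary~\ref{c:bb}. We know from
Section~\ref{s:est} that $t_*\le\bar t$. So we assume that $t_*=\bar t=T$,
and we must show that $\gamma>0$ and that (a) or (b) holds. We write
$\tau=T-t$. Note that $b'=-2(1-b)$ and $b=2\tau+O(\tau^2)$. We consider
only times at which $b\le\frac12$.

\subsection{Focusing coordinates.}
Put $x=by$ and $D(y,t)=m+\frac16x^3-\frac12by^2$. A direct computation
turns \eqref{e:m} into
\[
 D_t=y^2D_{yy}+b^{-2}D_y^2-\tfrac14b^4y^4 .
\]
The system \eqref{e:di} says that $\sum d_iy^i$ is a formal solution. Let
$P=\sum_{3\le i<j}d_iy^i$ and $E=D-P$. The coefficients of $P$ are
$O(b^5)$. Hence, for $0<y\le1$,
\begin{equation}\label{e:E}
 E_t=y^2E_{yy}+b^{-2}E_y^2+gE_y+R,\qquad |g|\le Cb^3y,\quad |R|\le Cb^4y^j .
\end{equation}
Here $g=2b^{-2}P_y$, and $R$ consists of the terms of degree at least $j$
in $b^{-2}P_y^2-\frac14b^4y^4$. Also
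\begin{equation}\label{e:mE}
 m=\frac{x^2}{4\tau}+E(x/b,t)+O(x^2)\qquad\text{for }x\le b .
\end{equation}
From Lemma~\ref{l:tay}, from \eqref{e:typeI}, and from $m\ge0$, we obtain
\begin{equation}\label{e:Eapr}
 E=d_j(t)y^j+o(y^j)\ \text{ as }y\to0\text{ for fixed }t,\qquad
 -C\le E\le C_0b^2y^2 .
\end{equation}
Since $E_y\ge-Cy$, Lemma~\ref{l:mp} applies to \eqref{e:E} on time
intervals that end before $T$.

\begin{lem}\label{l:E}
We have $\gamma>0$, and the following bounds hold.
\begin{itemize}
\item[(i)] $E\ge-(\gamma+o(1))y^j$ as $(y,t)\to(0,T)$.
\item[(ii)] For each $\gamma'<\gamma$ there is $\eta>0$ such that
$E\le-\gamma'y^j$ whenever $y^{j-2}\le\eta b$ and $b\le\eta$.
\item[(iii)] There is $c>0$ such that $E\le-c\min(y^j,by^2)$ for all small
$y$ and $b$.
\end{itemize}
\end{lem}

\begin{proof}
Choose $C_1$ so that $|R|\le C_1y^j$ and
$|(y^2\partial_y^2+g\partial_y)y^i|\le C_1y^i$ for $j\le i\le2j$. Put
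$\Gamma=|\gamma|+2$ and $C_2=C_1(\Gamma+1)$. Given $\eps\in(0,1)$, take
$t_1$ so close to $T$ that $|d_j(t_1)+\gamma|<\eps$ and
$C_2(T-t_1)\le\eps$. Set
\[
 \gamma_\pm(t)=\gamma\mp\bigl(\eps+C_2(t-t_1)\bigr),\qquad b_1=b(t_1).
\]
If the quadratic term is dropped from \eqref{e:E}, then $-\gamma_-y^j$ is a
subsolution and $-\gamma_+y^j$ is a supersolution.

\smallskip\noindent 1. (Lower bound.) The quadratic term is nonnegative. By
\eqref{e:Eapr} and Lemma~\ref{l:mp}, for large $\Lambda$ we have
\[
 E\ge-\gamma_-y^j-\Lambda e^{C_1t}y^{j+1}\qquad\text{on }(0,1]\times[t_1,T).
\]
This proves (i). If $\gamma<0$, then (i) contradicts $E\le C_0b^2y^2$ as
$t\uparrow T$ with $y$ small and fixed. Hence $\gamma>0$.

\smallskip\noindent 2. (Upper bound in the core.) In the region
$y^{j-2}\le\eta b$, $t\ge t_1$, consider
\[
 E^+=-\gamma_+y^j+\frac Bb\,y^{2j-2},\qquad B\eta^2=\Gamma\eta+C_0b_1 .
\]
If $\eta$ is small, then $E\le E^+$ at time $t_1$ by \eqref{e:Eapr}. On the
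lateral boundary,
\[
 E^+\ge(B\eta-\Gamma)y^j\ge C_0b^2y^2\ge E .
\]
In the region we have $|E^+_y|\le3jB\eta y^{j-1}$. So the residual of $E^+$
in \eqref{e:E} is at least
\[
 Bb^{-2}y^{2j-2}\bigl(2(1-b)-C_1b-9j^2B\eta^2\bigr).
\]
This is nonnegative if first $b_1$ and then $\eta$ are chosen small. Hence
$E\le(-\gamma+2\eps+By^{j-2}/b)y^j$ in the region, and (ii) follows after
decreasing $\eta$.

\smallskip\noindent 3. (Upper bound outside the core.) Let $\eta_0$
correspond to $\gamma'=\gamma/2$ in (ii). For small $y_*$, define $t_2$ by
$\eta_0b(t_2)=(2y_*)^{j-2}$. Part (ii) gives (iii) at $y=y_*$ for
$t\le t_2$. For $t\ge t_2$ and $\frac12\le u\le\frac32$, put
$V(u,t)=E(y_*u,t)/(by_*^2)$. Then
\[
 bV_t=2(1-b)V+bu^2V_{uu}+V_u^2+O(b^4)V_u+O(b^4),\qquad V\le3C_0b .
\]
By (ii), $V(\cdot,t_2)\le-\nu$ for some $\nu\in(0,\frac14]$. All of these
constants are independent of $y_*$. With $L=3C_0+1$, define
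\[
 V^+=-\nu w^2+Lb,\qquad w=\tfrac18+\Lambda\sqrt b-(u-1)^2 ,
\]
in the region where $w\ge\sqrt b$. Here $\Lambda\ge1$ is fixed below, and
$y_*$ is so small that $\Lambda\sqrt{b(t_2)}\le\frac18$. Thus $w\le\frac14$
and $|u-1|\le\frac12$ in the region. We have $V\le V^+$ at time $t_2$ and
where $w=\sqrt b$. In the region,
\[
 bV^+_t\ge(\nu\Lambda-2L)b,\qquad -2(1-b)V^+\ge\nu w^2-2Lb,\qquad
 (V^+_u)^2\le\nu w^2 .
\]
The other terms are bounded by $Cb$, with $C$ independent of $\Lambda$. So
$V^+$ is a supersolution when $\nu\Lambda\ge4L+C$. We conclude that
$V(1,t)\le-\nu/64+Lb\le-\nu/128$ for $t\ge t_2$, if $y_*$ is small. This
proves (iii).
\end{proof}

By \eqref{e:mE}, the lemma can be restated in terms of $v=x/(2\tau)$.
First,
\begin{equation}\label{e:low}
 m\ge\tau v^2-(\gamma+o(1))v^j-Cx^2\qquad\text{as }(v,\tau)\to(0,0).
\end{equation}
Second, for each $\gamma'<\gamma$ there is $\eta>0$ such that, for small
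$\tau$,
\begin{equation}\label{e:core}
 m\le\tau v^2-\gamma'v^j+Cx^2\quad\text{if }v^{j-2}\le\eta\tau,\qquad
 m\le\tau v^2-\gamma'v^j\quad\text{if }v^{j-2}=\eta\tau .
\end{equation}
The second bound follows from the first with a slightly larger $\gamma'$,
because $x^2=4\tau v^j/\eta$ on that curve. Third, there is $\rho>0$ with
the following property. For each $\eta>0$ there is $c_\eta\in(0,1)$ such
that, for small $\tau$,
\begin{equation}\label{e:out}
 m\le(1-c_\eta)\tau v^2\qquad\text{if }(\eta\tau)^{1/(j-2)}\le v\le\rho .
\end{equation}

\subsection{Proof of Theorem~\ref{t:focus}.}
If $p\in A$, then Theorem~\ref{t:struct}(ii) gives $m=(p^2+o(1))\tau$ at
$v=p$. By \eqref{e:out}, the set $A$ does not meet $(0,\rho]$. So if
$n(0,T)>0$, then (a) holds by Proposition~\ref{p:gap}.

Suppose now that $n(0,T)=0$, and let
$m_\eps(\xi,s)=\eps^{-j}m(\eps^{j-1}\xi,T+\eps^{j-2}s)$.

\smallskip\noindent 1. (Lower bound.) Fix $v>0$ and $\Lambda>|s|$. Apply
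\eqref{e:low} at $\tau=\Lambda\eps^{j-2}$, $x=2\Lambda\eps^{j-1}v$, and
then apply \eqref{e:har}. The error terms are $O(\eps^{2j-2})=o(\eps^j)$,
so
\[
 \liminf_{\eps\to0}m_\eps(\xi,s)\ge\Lambda v^2-\gamma v^j
 -\frac{(2\Lambda v-\xi)^2}{4(\Lambda+s)} .
\]
As $\Lambda\to\infty$, the right side tends to $v\xi+sv^2-\gamma v^j$.

\smallskip\noindent 2. (A supersolution.) Fix $\gamma'\in(0,\gamma)$. For
$\kappa>0$ put
\[
 h(v)=\Bigl(\frac1{j\gamma'v^{j-2}}+\frac1{2\kappa}\Bigr)^{-1},\qquad
 Y(v)=\int_0^vuh(u)\,du\le\min(\gamma'v^j,\kappa v^2),
\]
and for $\tau\ge-\kappa/2$ put
\[
 m^+(x,t)=\max_{v\ge0}\bigl(vx-\tau v^2-Y(v)\bigr).
\]
The function $h$ increases from $0$ to $2\kappa$. So for $x>0$ the
maximizer is the unique root of $x=v(2\tau+h(v))$. It is smooth, and
$xv_x\le v$. Moreover $m^+_x=v$ and $m^+_t=v^2$. For $x\le1$ we get
$x^2m^+_{xx}+\beta m^+_x\le(x^2-x)v\le0$, so $m^+$ is a supersolution of
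\eqref{e:m}. The bounds on $Y$ give
\begin{equation}\label{e:mplus}
 m^+\ge\frac{x^2}{4(\tau+\kappa)},\qquad
 m^+\ge\frac{x^2}{4\tau}-\gamma'\Bigl(\frac x{2\tau}\Bigr)^j\quad(\tau>0).
\end{equation}

\smallskip\noindent 3. (Comparison.) Take $\eta$ from \eqref{e:core}. Let
$l(t)=2\tau(\eta\tau)^{1/(j-2)}$ for $\tau>0$, and $l(t)=0$ for $\tau\le0$.
For small $\tau_1>0$ put $r=2\rho\tau_1$ and $\kappa=c_\eta\tau_1$. We
compare $m$ with $m^+$ in the region
\[
 l(t)<x<r,\qquad T-\tau_1<t\le T+\kappa/2 .
\]
By \eqref{e:mplus}, the inequality $m\le m^+$ follows from \eqref{e:out} at
the initial time, and from \eqref{e:core} where $x=l(t)>0$. Let $\omega$ be
the supremum of $n$ on $(0,r]\times[T-\tau_1,T+\tau_1]$. Since $n(0,T)=0$,
\eqref{e:usc} shows that $\omega\to0$ as $\tau_1\to0$. So if $\tau_1$ is
small, then on $x=r$,
\[
 m\le\omega^2\tau_1+\omega r\le\frac{r^2}{8\tau_1}\le m^+ .
\]
By Lemma~\ref{l:mp}, $m\le m^+$ throughout the region.

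\smallskip\noindent 4. (Passage to the limit.) As $\eps\downarrow0$, the
function $\eps^{-j}Y(\eps v)$ increases to $\gamma'v^j$, and the rescaled
maximizers stay bounded. Hence
\[
 \limsup_{\eps\to0}m_\eps(\xi,s)\le\max_{v\ge0}\,(v\xi+sv^2-\gamma'v^j)
\]
at the points that correspond to $x\ge l(t)$. At the other points the same
bound follows from \eqref{e:core}, by taking $v=\xi/(2|s|)$ on the right.
Letting $\gamma'\uparrow\gamma$ proves \eqref{e:ss} pointwise.

The convergence is locally uniform, because the limit is continuous,
$m_x\ge0$, and $m_t=J\ge-Cx^2$. Finally
$\partial_\xi^2m_\eps\ge-C\eps^{j-2}$, so $\partial_\xi m_\eps$ converges
wherever the limit is differentiable. The two asymptotic formulas in (b)
follow by taking $(\xi,s)=(1,0)$ and $(\xi,s)=(0,1)$. \hfill$\Box$

\subsection{Hot blackbodies.}

\begin{proof}[Proof of Corollary~\ref{c:bb}]
Let $F=1/(e^{x/\sigma(t)}-1)$. Then $F_x+F+F^2=(1-\sigma)F_x$, and
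\eqref{e:ric} gives $F_t=-2(\sigma-1)xF_x$. Hence
\[
 F_t-x^{-2}\Dx\bigl[x^4(F_x+F+F^2)\bigr]=(\sigma-1)\,x\,(xF)_{xx}\ge0,
\]
because $x/(e^x-1)$ is convex. By (K2), $n\le B_{\sigma(t)}\le\sigma(t)x$
for $t<\bar t$. So $t_*\ge\bar t$, and therefore $t_*=\bar t$. We also get
$\limsup\tau\sup(n/x)\le\frac12$, which rules out alternative (a).

It remains to find the order. We have
$B_\theta=\theta x-x^2/2+x^3/(12\theta)+O(x^5)$. So for $\nin=B_\theta$ we
have $d_3\equiv0$ and $d_4(0)=1/(48\theta^5)$. Put
$k=1-1/\theta=e^{-2\bar t}$. The substitution $u=e^{-2t}$ gives
\[
 \int_0^{\bar t}e^{-12t}b^4\,dt=\frac12\int_k^1u(u-k)^4\,du
 =\frac1{\theta^6}\Bigl(\frac1{12}+\frac{\theta-1}{10}\Bigr).
\]
By \eqref{e:di},
\[
 d_4(\bar t)=\frac1{(\theta-1)^6}
 \Bigl(\frac\theta{48}-\frac1{48}-\frac{\theta-1}{40}\Bigr)
 =-\frac1{240(\theta-1)^5}.
\]
Thus $j=4$ and $1/(4\gamma)=60(\theta-1)^5$. For general $\nin\le B_\theta$
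there are two cases. Either $\Dx^2\nin(0)<-1$, and then $j=3$. Or
$d_3\equiv0$ and $d_4(0)\le1/(48\theta^5)$, and then $d_4(\bar t)<0$ and
$j=4$.
\end{proof}

\section{Generic shocks}\label{s:gen}

We finish with the proof of Theorem~\ref{t:gen}. The idea is that if
$a<n(0,t_*)$, then adding soft photons advances the onset faster than
removing them delays it. The onset time then has a corner.

All the perturbed data have the same $\sigma_0$. By (K2), the onset time is
nonincreasing in each $\omega_k$, so it remains less than $\bar t$. Also by
(K2), the solutions are uniformly bounded on bounded time intervals. The
onset time is a Borel function of $\omega$, since $t_*<s$ is equivalent to
the open condition $m(0,s)>0$. By the theorems of Lebesgue and Fubini, it
has all its partial derivatives at almost every $\omega$.

Fix such an $\omega$ in $(0,1)^{\mathbb N}$. Let $n$ be the corresponding
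solution, with $T=t_*$, $a_+=n(0,T)$, and $a$ as in Theorem~\ref{t:shock}.
For fixed $k$, add $\lambda\psi_k/\!\int\psi_k$ to its data. Call the
resulting quantities $n^\lambda$, $m^\lambda$ and $T_\lambda$. Let
$\varrho=-dT_\lambda/d\lambda$ at $\lambda=0$, and put
\[
 U=m^\lambda-m=\lambda-\int_x^\infty(n^\lambda-n)\,dy .
\]

\smallskip\noindent 1. (Removing photons.) If $\lambda<0$, then
$n^\lambda\le n$, and so $m^\lambda(0,t)\ge m(0,t)-|\lambda|$. By
Theorem~\ref{t:shock}(i), $T_\lambda\le T+(1+o(1))|\lambda|/a_+^2$. Hence
$\varrho\le1/a_+^2$.

\smallskip\noindent 2. (Adding photons.) If $\lambda>0$, then $U\ge0$ by
the $L^1$ contraction, and $\cL U=U_x^2\ge0$. Also $U=\lambda$ for $t=0$,
$x\ge1/k$, and $U\to\lambda$ as $x\to\infty$, uniformly for $t\le T$. Since
$\cL(e^{4t}/x)\ge0$, Lemma~\ref{l:mp} on large intervals gives
$U\ge\lambda(1-e^{4t}/(kx))$.

Take $K_0$, $t_0$, $\rho$ and $\Phi$ as in the proof of
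Theorem~\ref{t:shock}, and let $k>e^{4T}/\rho$. By \eqref{e:rho} and
Lemmas~\ref{l:mp} and~\ref{l:bar},
\[
 U\ge\lambda\bigl(1-e^{4T}/(k\rho)\bigr)\Phi\qquad
 \text{on }(0,1]\times[t_0,T].
\]
At the point $(x_1,T-\tau)$ with $x_1=2a\tau$, Theorem~\ref{t:struct}(ii)
gives $m=(a^2+o(1))\tau$, so $z\to\infty$ as $\tau\to0$. Taking
$\tau=S\lambda$ with $S$ fixed, we obtain
\begin{gather*}
 m^\lambda(x_1,T-\tau)\ge(a^2S+\vartheta-o(1))\lambda,\\
 \vartheta=\bigl(1-e^{4T}/(k\rho)\bigr)\bigl(1-12K_0(T-t_0)\bigr)^3 .
\end{gather*}
Let $h=T_\lambda-(T-\tau)\le\tau$. If $h>0$, apply \eqref{e:har} to
$m^\lambda$ with $(x_2,t_2)=(0,T_\lambda)$; its constants are uniform in
$\lambda$. This gives
\[
 h\le(1+o(1))\frac{a^2S^2\lambda}{a^2S+\vartheta},
\]
a bound that is trivial if $h\le0$. Since $T-T_\lambda=S\lambda-h$, we find
$\varrho\ge S\vartheta/(a^2S+\vartheta)$. Letting $S\to\infty$ gives
$\varrho\ge\vartheta/a^2$.

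\smallskip\noindent 3. (Conclusion.) The two steps give
$a^2\ge\vartheta a_+^2$. Let $k\to\infty$, and then let $t_0\uparrow T$
with $K_0$ fixed. Then $\vartheta\to1$, so $a=a_+$ and $A=\{0,a\}$.
\hfill$\Box$

\end{document}
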